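\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Solutions with prescribed ends]{Finite Morse index solutions to the Allen-Cahn equation in $\R^2$ with prescribed ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two global existence theorems for multiple-end solutions of the Allen-Cahn equation in the plane. First, for every double-well potential, any $k$ half-lines whose directions are distinct and satisfy $|e_1+\dots+e_k|>k-2$ are consecutive ends of a $2k$-end solution. For $k=3$ this condition is also necessary. Second, for every even potential, any $k$ lines through the origin form the blowing down limit of a $2k$-end solution, provided they avoid a null set which does not depend on the potential and is empty for $k\leq3$.
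\end{abstract}

\maketitle

\section{Introduction}

Let $W\in C^\infty([-1,1])$ be a double-well potential, by which we mean that $W>0$ in $(-1,1)$, $W(\pm1)=W'(\pm1)=0$ and $W''(\pm1)>0$. We consider entire solutions of
\begin{equation}\label{AC}
\Delta u=W'(u),\quad |u|\leq1\quad\mbox{in }\R^2 .
\end{equation}
Denote by $g$ the one dimensional solution with $g'=\sqrt{2W(g)}$ and $g(0)=0$, and put $\sigma=\int_\R (g')^2$. Points of the plane are written $X=(x,y)$.

Fix $k\geq2$. A \emph{configuration of $2k$ ends} consists of real numbers $a_1,\dots,a_{2k}$ and of angles $\theta_1<\dots<\theta_{2k}<\theta_{2k+1}:=\theta_1+2\pi$ with $\theta_{i+1}-\theta_i<\pi$. Set
\[
e_i=(\cos\theta_i,\sin\theta_i),\quad \nu_i=(-\sin\theta_i,\cos\theta_i),\quad x_i=e_i\cdot X,\quad y_i=\nu_i\cdot X ,
\]
with indices taken modulo $2k$. The $i$-th end is the half-line $\{y_i=a_i,\ x_i>0\}$, and we identify two half-lines if they differ by a bounded set. Let $\Omega_i$ be the cone around $e_i$ bounded by the bisectors of the two adjacent angles. We call $u$ a \emph{$2k$-end solution} with these ends if it solves \eqref{AC} and
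\[
u-g_i\in L^2(\Omega_i)\quad\mbox{for all }i,\qquad\mbox{where } g_i(X):=g\big((-1)^i(y_i-a_i)\big).
\]
The convergence is then exponential. As $\varepsilon\to0$, the energy of $u(X/\varepsilon)$ concentrates with multiplicity one on the rays $\R_+e_i$. This cone is the \emph{blowing down limit} of $u$, and $\sum_ie_i=0$.

For standard potentials such as $W(u)=(1-u^2)^2/4$, the multiple-end solutions are exactly the finite Morse index solutions which are not one dimensional. One implication is due to Kowalczyk, Liu and Pacard \cite{KLP1}. The other was proved by Wang \cite{Wang} under a linear bound on the energy, and by Wang and Wei \cite{WW} in general. For recent counterparts in higher dimensions see \cite{FS,LWWW,LZ}.

These results describe the behavior of a given solution at infinity. We study the converse problem, that is, which behavior occurs. Near a nondegenerate solution, the $2k$-end solutions depend on $2k$ parameters \cite{DKP}, so at best one half of the ends can be chosen freely. Our first theorem says that this can be done.

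\begin{thm}\label{thm ends}
Let $W$ be any double-well potential and $k\geq 2$. Let $\ell_1,\dots,\ell_k$ be half-lines with distinct unit directions $e_1,\dots,e_k$ satisfying
\begin{equation}\label{cond}
|e_1+\dots+e_k|>k-2 .
\end{equation}
Then there is a $2k$-end solution of \eqref{AC} which has $\ell_1,\dots,\ell_k$ as consecutive ends. Moreover, the set of all such solutions is compact, and it remains so when $(\ell_1,\dots,\ell_k)$ ranges over a compact set of admissible data.
\end{thm}

Here compactness refers to convergence in $C^2_{loc}$ together with convergence of the ends. No restriction is placed on the positions of the half-lines. Since $\sum_{i=1}^{2k}e_i=0$ and the number of ends is even, \eqref{cond} says that the given ends cannot be balanced by fewer than $k$ others.

Next we prescribe the whole blowing down limit. For the sine-Gordon potential it is always a union of lines, by a theorem of Liu and Wei \cite{LW}. Hence only unions of lines can occur for all potentials. Almost all of them do.

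\begin{thm}\label{thm cone}
For each $k\geq2$ there is a set $\mathcal E_k$ of $k$-tuples of distinct lines through the origin, independent of $W$, with the following properties.
\begin{itemize}
\item[(i)] Assume that $W$ is even or that $k$ is even. If $\Lambda\notin\mathcal E_k$, then $\Lambda$, as well as every $k$-tuple close enough to $\Lambda$, is the blowing down limit of a $2k$-end solution satisfying $u(-X)=(-1)^ku(X)$.
\item[(ii)] $\mathcal E_k$ has measure zero. It contains no $k$-tuple whose slopes are algebraically independent over $\mathbb Q$.
\item[(iii)] $\mathcal E_2$ and $\mathcal E_3$ are empty.
\end{itemize}
\end{thm}

For six ends both theorems are free of restrictions.

\begin{coro}\label{six}
Three half-lines are consecutive ends of a six-end solution if and only if their directions are distinct and lie in an open half-plane. If $W$ is even, any three distinct lines through the origin form the blowing down limit of a six-end solution.
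\end{coro}

For $k=2$ and standard even potentials, solutions with every angle were obtained by Kowalczyk, Liu and Pacard \cite{KLP1,KLP2}, using the two reflection symmetries found by Gui \cite{Gui2}. For $k\geq3$ and a general potential, we know of three earlier constructions. The solutions of Alessio, Calamai and Montecchiari \cite{ACM} have dihedral symmetry. Those of del Pino, Kowalczyk, Pacard and Wei \cite{DKPW} have almost parallel ends. Those of Kowalczyk, Liu, Pacard and Wei \cite{KLPW} are glued from four-end solutions placed far apart. The last two constructions are perturbative and describe parts of the boundary of the moduli space. The solutions in \cite{KLPW} come arbitrarily close to any given directions, but only as their crossings move apart. The full moduli space is known only for the integrable sine-Gordon equation \cite{LW}.

Our proofs deform $W$ to the sine-Gordon potential and use a degree argument. The integrable case has been used before, in a different way, by Chodosh and Mantoulidis \cite{CM}. The main point is an a priori bound along the deformation, for which no control of the Morse index is available. We work with the convex function introduced by Smyrnelis \cite{Sm} and applied to blowing down limits in \cite{Wang}. If compactness fails, this function converges after scaling to a piecewise affine one, whose subdifferentials are convex polygons with integer sides and even perimeter. An elementary property of such polygons (Lemma \ref{parity}) rules out this limit. It is a relative of the inequalities for equilateral polygons which appear in the theory of saddle towers, see \cite{PT}.

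Two cases are left open. For $k\geq4$ the set $\mathcal E_k$ is not empty, and we do not know whether its elements are blowing down limits. We also do not know whether, for $k\geq4$, condition \eqref{cond} can be relaxed to the requirement that the directions lie in an open half-plane.

Section 2 describes the blowing down limits of sequences of solutions, and Section 3 reduces compactness to a bound on a single radius. This bound is proved in Section 4. The set $\mathcal E_k$ is studied in Section 5, and the existence proofs are completed in Section 6.

\section{The blowing down limit}

Put
\[
W_0(s)=\frac{1+\cos\pi s}{\pi^2},\qquad W_t=(1-t)W_0+tW,\quad 0\leq t\leq1 .
\]
Each $W_t$ is a double-well potential. From now on a \emph{solution} is a solution of \eqref{AC} with one of the potentials $W_t$. We usually drop $t$ from the notation for $W$, $g$ and $\sigma$, and along a sequence of solutions we assume that the parameters $t$ converge. The constants $c,C>0$ do not depend on $t$.

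All derivatives of a solution are bounded. Fix $\delta_0>0$ such that $W''(s)\geq c$ for $1-\delta_0\leq|s|\leq1$, and let $\mathcal T(u)=\{|u|\leq1-\delta_0\}$. By the maximum principle and elliptic estimates,
\begin{equation}\label{decay}
1-|u(X)|+|\nabla u(X)|\leq Ce^{-c\dist(X,\mathcal T(u))}.
\end{equation}
Modica's inequality \cite{Modica} states that $Q:=W(u)-\frac12|\nabla u|^2\geq0$. By \eqref{AC} the rows of the matrix $QI+\nabla u\otimes\nabla u$ are curl free. So, as in \cite{Sm,Wang}, there is a convex function $U$ with
\begin{equation}\label{Airy}
\sigma\nabla^2U=QI+\nabla u\otimes\nabla u,\qquad \sigma\Delta U=2W(u).
\end{equation}
Unless stated otherwise we normalize it by $U(0)=0$ and $\nabla U(0)=0$.

For any convex function $V$ on $\R^2$, the quantity
\[
M_V(r):=\frac{\Delta V(B_r)}{r}=\int_{S^1}\partial_rV(r\omega)\,d\omega
\]
is nondecreasing in $r$. If it is bounded, then $V$ is Lipschitz. In this case let $P(V)$ be the closed convex hull of the values of $\nabla V$. Writing $h_P$ for the support function of a convex set $P$, we have
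\[
\lim_{R\to\infty}\frac{V(RX)}R=h_{P(V)}(X),\qquad \lim_{r\to\infty}M_V(r)=\Per P(V),
\]
where the perimeter of a segment is twice its length. We will also use two standard facts. The perimeter is strictly monotone under inclusion of compact convex sets. If convex functions $V_j$ converge to $V$ and $X_j\to X$, then subgradients of $V_j$ at $X_j$ accumulate only in $\partial V(X)$.

We call a Lipschitz convex function $V$ a \emph{net} if the following conditions hold.
\begin{itemize}
\item $V$ is locally affine outside a locally finite union of straight \emph{edges}, which meet only at \emph{vertices}.
\item The jump of $\nabla V$ across each edge has positive integer length, the \emph{multiplicity} of the edge.
\item At each vertex the sum of the multiplicities is even.
\end{itemize}
At a vertex $X$, the subdifferential $\partial V(X)$ is a convex polygon with nonempty interior. The outer normals of its sides are the directions of the edges leaving $X$, and the lengths of its sides are their multiplicities. In particular these directions do not all lie in an open half-plane.

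The next lemma is the planar case of the theorem of Hutchinson and Tonegawa \cite{HT}. We give a proof because the potential varies along the sequence.

\begin{lem}\label{limit}
Let $u_j$ be solutions whose functions $U_j$ are uniformly Lipschitz. Suppose that $R_j\to\infty$ and $U_j(R_jX)/R_j\to V(X)$ locally uniformly. Then $V$ is a net, and the sets $\mathcal T(u_j)/R_j$ accumulate only on its edges and vertices.
\end{lem}

\begin{proof}
The normalization of $U_j$ plays no role in this proof.

\textbf{Step 1.} Let $Z$ be the set of accumulation points of the sets $\mathcal T(u_j)/R_j$. If $X\in\mathcal T(u_j)$, then $\Delta U_j(B_1(X))\geq c$. By the monotonicity of $M$ we get $\Delta U_j(B_r(X))\geq cr$ for $r\geq1$. Hence $\Delta V(B_r(X))\geq cr$ for all $X\in Z$ and $r>0$, and so $Z$ has locally finite length. By \eqref{decay}, $V$ is locally affine outside $Z$. Thus $Z$ is the support of $\Delta V$. Along a subsequence, $u_j(R_j\,\cdot)$ converges to $1$ or to $-1$ in each component of $\R^2\setminus Z$.

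\textbf{Step 2.} Suppose that, in the square $(-2,2)^2$, $V$ differs from $m|y|/2$ by an affine function, where $m>0$. We claim that $m$ is an integer, and that it is odd exactly when the limits of $u_j(R_j\,\cdot)$ on the two sides of $\{y=0\}$ differ.

We omit the index $j$. Since $V_{xx}=0$, the integral of $\sigma U_{xx}=Q+u_x^2$ over $[-\frac32R,\frac32R]^2$ is $o(R)$. Since $\Delta u_x=W''(u)u_x$, the integral of $u_{xx}^2$ over $[-R,R]^2$ is $o(R)$ as well. So we can choose $x\in[-R,R]$ with
\[
\int_{-R}^R\big(Q+u_x^2+u_{xx}^2\big)(x,y)\,dy\to0 .
\]
Let $v=u(x,\cdot)$. Integrating $\sigma U_{yy}=Q+u_y^2$, we find $\int_{-R}^R(v')^2=m\sigma+o(1)$. The function $W(v)-\frac12(v')^2=Q+\frac12u_x^2$ is uniformly Lipschitz and tends to zero in $L^1(-R,R)$. Therefore it tends to zero uniformly.

Fix $\delta<\delta_0$. For large $j$, the set $\{|v|<1-\delta\}$ consists of $N$ intervals, on each of which $v$ runs monotonically between the values $\pm(1-\delta)$. Each of them contributes $\sigma+O(\delta)+o(1)$ to $\int(v')^2$, and so $N$ is bounded. Let $I$ be one of the $N+1$ remaining intervals, with $v\geq1-\delta$ on $I$, say. Multiply $v''=W'(v)-u_{xx}$ by $1-v$ and use $W'(v)\leq-c(1-v)$. This gives
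\[
\int_I(v')^2\leq C\delta+C\int_Iu_{xx}^2 .
\]
Thus $|m-N|\leq C\delta+o(1)$. Since $\delta$ is arbitrary, $m$ is an integer and $N=m$ for small $\delta$ and large $j$. The claim follows.

\textbf{Step 3.} The map $\nabla V$ is locally of bounded variation, and its derivative is concentrated on a set of locally finite length. So this derivative has only a jump part \cite[Section 3.9]{AFP}:
\[
\nabla^2V=m\,\nu\otimes\nu\,\mathcal H^1\lfloor_J ,
\]
where $J$ is rectifiable with normal $\nu$. The cofactor of a Hessian is divergence free, which means that $(J,m)$ is a stationary varifold. At a jump point, the blow up of $V$ is an affine function plus $m|\nu\cdot X|/2$. By a diagonal argument it is again a limit of the kind considered in the lemma. Hence $m$ is an integer by Step 2.

By a theorem of Allard and Almgren \cite{AA}, a stationary integral varifold of dimension one is locally a finite sum of segments with constant multiplicities. By Step 2, the limit of $u_j(R_j\,\cdot)$ changes sign exactly across the edges of odd multiplicity. Going once around a vertex, we see that the sum of the multiplicities there is even.
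\end{proof}

\begin{lem}\label{finite}
A net $V$ has finitely many edges, and $P(V)$ is a polygon, possibly degenerate, with sides of integer length. The unbounded edges point in the directions of the outer normals of $P(V)$. The multiplicities of those with a given direction add up to the length of the corresponding side.
\end{lem}

\begin{proof}
Let $P=P(V)$, $\omega\in S^1$ and $\eta>0$. Far from the origin, in a narrow cone around $\omega$, the gradient of $V$ stays within $\eta$ of the face $\partial h_P(\omega)$. If this face has length less than $1$, there can be no edge there. Then $V$ is affine there, and $h_P$ is linear near $\omega$. Only finitely many faces have length at least $1$, so $P$ is a polygon.

Consider a side of length $m$, say with $\omega=(1,0)$. Far out in the cone, the jumps of $\nabla V$ have length at least $1$ and first component at most $2\eta$. So the edges make angles $\vartheta_E=O(\eta)$ with the $x$-axis. On the boundary rays of the cone, far out, $\nabla V$ equals the endpoints of the side. Adding the jumps of $V_y$ along a vertical segment across the cone which avoids the vertices, we get
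\[
\sum_Em_E\cos\vartheta_E=m ,
\]
where $m_E$ are the multiplicities. Hence the integer $\sum m_E$ lies between $m$ and $m(1+C\eta^2)$. As $\eta$ is arbitrary, $m$ is an integer, $\sum m_E=m$, and all $\vartheta_E$ vanish far from the origin.
\end{proof}

The a priori estimates in this paper rest on the following lemma.

\begin{lem}\label{parity}
Let $X$ be a vertex of a net, and let $E$ be an edge of multiplicity one at $X$. Then the directions of the other edges leaving $X$ do not lie in an open half-plane.
\end{lem}

\begin{proof}
The polygon $K=\partial V(X)$ has integer sides and perimeter $2n$ with $n\geq2$. Let $AB$ be the side of length $1$ corresponding to $E$. If the lemma fails, the rest of $\partial K$ is a convex arc of total turning less than $\pi$.

Let the points $A(s)$ and $B(s)$ start from $A$ and $B$ and move toward each other along this arc at unit speed, for $0\leq s\leq n-1$. Let $\alpha(s)$ and $\beta(s)$ be the angles between the chord $A(s)B(s)$ and the remaining arc at its two endpoints. Their sum is the total turning of the remaining arc, so it is less than $\pi$. Hence, for almost every $s$,
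\[
\frac{d}{ds}|A(s)-B(s)|=-\cos\alpha(s)-\cos\beta(s)<0 .
\]
It follows that $|A(n-1)-B(n-1)|<1$. On the other hand, at $s=n-1$ the remaining arc has length $1$. It has no corner in its interior, because corners occur only at integer values of the arc length. So it is a segment of length $1$, a contradiction.
\end{proof}

We also need the multiplicity one property of \cite{Wang} for limits of solutions, whose Morse index is unknown.

\begin{lem}\label{mult one}
If $u$ is a solution and $U$ is Lipschitz, then every side of $P(U)$ has length $1$.
\end{lem}

\begin{proof}
By Lemmas \ref{limit} and \ref{finite}, $P(U)$ is a polygon with integer sides. After a rotation and the subtraction of a linear function from $U$, a given side is $\{0\}\times[0,m]$, with outer normal $(1,0)$. Then $U_x\leq0$ in $\R^2$.

For small $\lambda>0$, Lemma \ref{limit} and \eqref{decay} show that $\nabla^2U$ decays exponentially along the rays $y=\pm\lambda x$, $x>0$. So the tangent planes of $U$ along these rays converge to affine functions $my+c_+$ and $c_-$. By convexity $U\geq\max\{my+c_+,c_-\}$. Therefore, as $x\to+\infty$, $U(x,y)$ decreases to a finite convex function $G(y)$ with the same lower bound. In particular $\int_\R G''\geq m$.

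A limit $u_\infty$ of the translates $u(x+n,y)$ is a solution which satisfies \eqref{Airy} with $G(y)$ in place of $U$. Thus $Q$ and $\partial_xu_\infty$ vanish identically, and $u_\infty$ is $\pm1$ or $g(\pm y-b)$. Then $\int_\R G''\leq1$, and so $m=1$.
\end{proof}

\section{Compactness of the ends}

Let $u$ be a $2k$-end solution. By the definition and the Cauchy-Schwarz inequality, the integral of $|W(u)-W(g_i)|$ over $\Omega_i\cap B_R$ is $O(\sqrt R)$. Hence $M_U$ is bounded, and $P=P(U)$ satisfies $\Delta h_P=\sum_i\mathcal H^1\lfloor_{\R_+e_i}$. In other words, $P$ is a polygon with $2k$ sides of length $1$ and outer normals $e_i$. We denote its vertices by $p_i$, so that $p_i-p_{i-1}=\nu_i$ and $h_P=p_i\cdot X$ between the rays $e_i$ and $e_{i+1}$. Strictly between these rays, $u$ tends to $(-1)^i$ at infinity.

Define the \emph{core radius} of $u$ by
\[
s(u):=\min\Big\{r>0: M_U(r)=2k-\tfrac12\Big\}.
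\]
Since $M_U(r)\leq Cr$, we have $s(u)\geq c$.

In this section $u_j$ is a sequence of $2k$-end solutions and $s_j=s(u_j)$. Quantities attached to $u_j$ carry the index $j$. The polygons $P_j=P(U_j)$ contain the origin and have perimeter $2k$, so the functions $U_j$ are uniformly Lipschitz. After passing to a subsequence, we have
\begin{equation}\label{subseq}
e_i^j\to e_i,\quad p_i^j\to p_i,\quad P_j\to P,\quad \frac{U_j(s_jX)}{s_j}\to V(X).
\end{equation}
We can also assume that either $s_j\to\infty$, in which case $V$ is a net, or $s_j$ and $u_j$ converge. The polygon $P$ has perimeter $2k$ and outer normals $e_i$, some of which may now coincide. In both cases $\Delta V$ does not charge circles, and so $M_V(1)=2k-\frac12$.

\begin{lem}\label{outer}
\begin{itemize}
\item[(i)] $P(V)=P$.
\item[(ii)] If $R_j/s_j\to\infty$, then $U_j(R_jX)/R_j\to h_P(X)$.
\item[(iii)] If $K$ is a closed cone containing none of the vectors $e_i$, there are constants $L,c,C$ such that, for large $j$,
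\[
1-|u_j|+|\nabla u_j|\leq Ce^{-c|X|}\quad\mbox{in }K\setminus B_{Ls_j}.
\]
\end{itemize}
\end{lem}

\begin{proof}
We have $P(V)\subset P$ and $\Per P(V)\geq2k-\frac12$. By Lemmas \ref{limit} and \ref{finite}, $\Per P(V)$ is an integer. This proves (i).

By (i), $M_V(r)\to2k$ as $r\to\infty$. By monotonicity, $M_{U_j}(rR_j)\to2k$ for every $r>0$. So any limit $V'$ of $U_j(R_j\,\cdot)/R_j$ has $M_{V'}\equiv\Per P=\int_{S^1}h_P$. Since $\partial_rV'(r\omega)\leq h_P(\omega)$ and $V'(0)=0$, we get $V'=h_P$. This is (ii), and it applies to subsequences as well.

Let $K'$ be a slightly wider cone than $K$. If there were points $X_j\in K'\cap\mathcal T(u_j)$ with $|X_j|/s_j\to\infty$ along a subsequence, then (ii) with $R_j=|X_j|$ would contradict Lemma \ref{limit}. So (iii) follows from \eqref{decay}.
\end{proof}

\begin{prop}\label{compact}
If $s_j$ is bounded, then a subsequence of $u_j$ converges to a $2k$-end solution, the ends converge to its ends, and
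\begin{equation}\label{exp}
|u_j-g_i^j|\leq Ce^{-c|X|}\quad\mbox{in }\Omega_i^j
\end{equation}
with constants independent of $j$.
\end{prop}

\begin{proof}
By Lemma \ref{outer}(i), $P$ is the polygon of the limit solution. By Lemma \ref{mult one} its sides have length $1$. So the $2k$ directions $e_i$ are distinct, and consecutive ones make angles less than $\pi$. It remains to prove \eqref{exp} and to bound $a_i^j$.

Fix $i$. Rotating each $u_j$, and reflecting it if $i$ is odd, we may assume that $e_i^j=(1,0)$ and $g_i^j=g(y-a_i^j)$. Choose $\lambda>0$ so that $\{|y|\leq4\lambda x\}\subset\Omega_i^j$ for large $j$, and let $I_x=[-3\lambda x,3\lambda x]$. By Lemma \ref{outer}(iii),
\begin{equation}\label{gap}
|u_j-\operatorname{sgn}y|+|\nabla u_j|\leq Ce^{-c|X|}\quad\mbox{in }\Omega_i^j\cap\{|y|\geq\lambda x\}.
\end{equation}
So on the rays $y=\pm3\lambda x$ the gradient $\nabla U_j$ is within $Ce^{-cx}$ of $p_i^j$ and $p_{i-1}^j$ respectively. The difference of these two vectors is $(0,1)$. Integrating \eqref{Airy} in $y$ and omitting the index $j$, we obtain the Hamiltonian identities of Gui \cite{Gui1}:
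\begin{equation}\label{Ham}
\int_{I_x}(Q+u_y^2)\,dy=\sigma+O(e^{-cx}),\qquad\int_{I_x}u_xu_y\,dy=O(e^{-cx}).
\end{equation}

\textbf{Step 1.} For each $x$ large let $h=h_j(x)\in I_x$ be a zero of $u_j(x,\cdot)$. We claim that, as $j$ and $x$ tend to infinity,
\begin{equation}\label{close}
\|u(x,\cdot)-g(\cdot-h)\|_{L^\infty(I_x)}+\|u_y(x,\cdot)-g'(\cdot-h)\|_{L^2(I_x)}\to0 .
\end{equation}
Take any subsequence and any points $X_j=(x^j,y^j)$ with $x^j\to\infty$ and $y^j\in I_{x^j}$. By Lemma \ref{outer}(ii), for fixed $X$ the vectors $\nabla U_j(X_j+X)$ accumulate on the side $[p_{i-1},p_i]$, where the first coordinate is constant. So every limit of the translates $u_j(X_j+\cdot)$ has $U_{xx}\equiv0$. Such a limit is $\pm1$ or $g(\pm y-b)$.

Each nonconstant limit takes up the whole amount $\sigma$ in the first identity of \eqref{Ham}. One such limit is centered at $(x,h)$. Hence $|u|\to1$ at all points of $\{x\}\times I_x$ whose distance from $(x,h)$ tends to infinity, and no part of $\int u_y^2$ escapes from $(x,h)$. The sign is fixed by \eqref{gap}. This proves \eqref{close}.

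\textbf{Step 2.} Let $\zeta$ be a cutoff function supported in $(-3\lambda,3\lambda)$ and equal to $1$ on $[-2\lambda,2\lambda]$. Put
\[
w=\zeta(y/x)\,u_x,\qquad q(x)=\int_\R w^2\,dy .
\]
By \eqref{gap} and \eqref{Ham}, we have $\Delta w=W''(u)w+O(e^{-cx})$ and $\int wu_y\,dy=O(e^{-cx})$. The operator $-\partial_y^2+W''(g)$ is nonnegative, and $0$ is a simple isolated eigenvalue with eigenfunction $g'$. So there is a constant $\mu>0$, independent of $t$, such that
\[
\int\big(w_y^2+W''(g(y-h))w^2\big)\,dy\geq\mu q-C\Big(\int w\,g'(y-h)\,dy\Big)^2 .
\]
Combining this with \eqref{close}, we get for large $j$ and $x$
\[
q''\geq2\int\big(w_y^2+W''(u)w^2\big)\,dy-Ce^{-cx}\geq\mu q-Ce^{-cx}.
\]
Since $q\leq Cx$, the maximum principle gives $q\leq Ce^{-cx}$, with a smaller $c$. By elliptic estimates, $|u_x|\leq Ce^{-cx}$ for $|y|\leq\lambda x$. Integrating from $x$ to $+\infty$, we obtain $|u_j-g(y-a_i^j)|\leq Ce^{-cx}$ in this cone.

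For a fixed large $x$, the function $u_j(x,\cdot)$ has a zero with $|y|\leq\lambda x$. Therefore $a_i^j$ is bounded. Together with \eqref{gap} this proves \eqref{exp}.
\end{proof}

Proposition \ref{compact} applies in particular to a constant sequence. So every $2k$-end solution satisfies \eqref{exp}, and by elliptic estimates the same holds for derivatives.

\section{The bound on the core radius}

We first record what the ends say about the function $U$.

\begin{lem}\label{heights}
For a $2k$-end solution there are numbers $c_i$ such that $U\geq p_i\cdot X+c_i$ in $\R^2$, and $U-p_i\cdot X-c_i$ tends to zero along every ray strictly between $e_i$ and $e_{i+1}$. Moreover $|c_i-c_{i-1}|\leq|a_i|+C$, where $C$ depends only on the family $(W_t)$.
\end{lem}

\begin{proof}
The Hessian of $U$ decays exponentially in closed cones strictly between $e_i$ and $e_{i+1}$. So the tangent planes of $U$ converge there to an affine function $p_i\cdot X+c_i$, which lies below $U$ by convexity. In the coordinates $(x,y)=(x_i,y_i)$, an integration by parts and \eqref{exp} give
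\[
c_{i-1}-c_i=\lim_{x\to+\infty}\int_{I_x}y\,U_{yy}\,dy=\frac1\sigma\int_\R y\,(\partial_yg_i)^2\,dy=a_i+O(1).\qedhere
\]
\end{proof}

Next, observe that
\begin{equation}\label{half}
\mbox{$k$ unit vectors whose sum is longer than $k-2$ lie in an open half-plane.}
\end{equation}
Indeed, measure their angles from the direction of the sum, with values in $(-\pi,\pi]$. If two of these angles differed by $\pi$ or more, the sum of their cosines would be nonpositive. The sum of the vectors would then have length at most $k-2$.

Thus the half-lines in Theorem \ref{thm ends} can be labelled so that $\theta_1<\dots<\theta_k<\theta_1+\pi$.

\begin{prop}\label{bound A}
Let $\mathcal K$ be a compact set of data $(\theta_i,a_i)_{1\leq i\leq k}$ satisfying \eqref{cond} and $\theta_1<\dots<\theta_k<\theta_1+\pi$. Then $s(u)$ is bounded, uniformly in $t$, over all $2k$-end solutions whose first $k$ ends belong to $\mathcal K$.
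\end{prop}

\begin{proof}
Suppose that $s_j\to\infty$, and pass to the limit as in \eqref{subseq}. Then $V$ is a net with $P(V)=P$ and $M_V(1)=2k-\frac12$. The limit directions $e_1,\dots,e_k$ are pairwise non-parallel, and $D:=|e_1+\dots+e_k|>k-2$.

\textbf{Step 1.} Suppose that $e_i\neq e_{i+1}$, and take a ray strictly between these two directions. By Lemma \ref{outer}(iii), on this ray and for $|X|\geq Ls_j$,
\[
|U_j(X)-p_i^j\cdot X-c_i^j|\leq Ce^{-c|X|}.
\]
So $c_i^j/s_j$ converges, and $V=p_i\cdot X+\lim_jc_i^j/s_j$ far out on the ray. This applies to $i=1$. By Lemma \ref{heights}, the sequences $c_i^j/s_j$ have the same limit for all $0\leq i\leq k$. We subtract this limit from $V$. Then
\begin{equation}\label{above}
V\geq p_i\cdot X\quad\mbox{in }\R^2,\qquad 0\leq i\leq k .
\end{equation}
Moreover, if $0\leq i\leq k$ and $e_i\neq e_{i+1}$, then $V=p_i\cdot X$ on the unbounded face between these two directions.

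\textbf{Step 2.} The sum of $e_{k+1},\dots,e_{2k}$ also has length $D$. By \eqref{half} there is a vector $\xi$ with $\xi\cdot e_i>0$ for all $i>k$. By Lemma \ref{finite}, we can choose $\xi$ so that it is not orthogonal to any edge of $V$.

Consider an unbounded edge whose direction $e$ satisfies $\xi\cdot e<0$. Then $e=e_i$ for some $i\leq k$, and $e_i$ differs from $e_{i-1}$ and $e_{i+1}$. So this edge has multiplicity one, and it is the only unbounded edge with this direction. By Step 1 it separates the faces where $V=p_{i-1}\cdot X$ and $V=p_i\cdot X$. Hence it lies on the line $\R e_i$.

Since $P$ has nonempty interior, $V$ has vertices. Let $X_0$ be a vertex minimizing $\xi\cdot X$. Every edge leaving $X_0$ in a direction $e$ with $\xi\cdot e<0$ is unbounded. There is at least one such edge, and by Lemma \ref{parity} there are at least two. They lie on two distinct lines through the origin. Therefore $X_0=0$ and $V(0)=0$.

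\textbf{Step 3.} By \eqref{above}, the polygon $\partial V(0)$ contains $p_0,\dots,p_k$. So its perimeter is at least $k+D>2k-2$. This perimeter is an even integer and $\partial V(0)\subset P$, hence $\partial V(0)=P$. It follows that $V=h_P$, and so $M_V(1)=2k$. This is a contradiction.
\end{proof}

We now turn to Theorem \ref{thm cone}. A $k$-tuple $\Lambda$ of distinct lines through the origin determines $2k$ directions with $e_{i+k}=-e_i$. Let $P_\Lambda$ be the polygon centered at the origin which has sides of length $1$ and these outer normals. We define $\mathcal E_k$ to be the set of all $\Lambda$ for which there is an even net $V$ with
\begin{equation}\label{exc}
V(0)=0,\qquad P(V)=P_\Lambda,\qquad V\neq h_{P_\Lambda}.
\end{equation}
This definition does not involve the potential. We call a $2k$-end solution \emph{symmetric} if $u(-X)=(-1)^ku(X)$.

\begin{prop}\label{bound B}
Assume that $W$ is even or that $k$ is even, and let $\Lambda\notin\mathcal E_k$. Then there is a neighborhood of $\Lambda$ such that $s(u)$ is bounded, uniformly in $t$, over all symmetric $2k$-end solutions with blowing down limit in this neighborhood.
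\end{prop}

\begin{proof}
Otherwise there are symmetric solutions $u_j$ with $s_j\to\infty$ whose blowing down limits converge to $\Lambda$. The functions $U_j$ are even. So the limit $V$ in \eqref{subseq} is an even net with $V(0)=0$. By Lemma \ref{outer}(i), $P(V)=P_\Lambda$. Since $M_V(1)<2k$, we have $V\neq h_{P_\Lambda}$. Thus $\Lambda\in\mathcal E_k$, a contradiction.
\end{proof}

\section{The exceptional set}

In this section we prove parts (ii) and (iii) of Theorem \ref{thm cone}. Let $V$ be an even net satisfying \eqref{exc}. By Lemma \ref{finite}, it is the maximum of finitely many affine functions. It has exactly one unbounded edge in each direction $e_i$, and this edge has multiplicity one and lies on a line $\{y_i=a_i\}$. Since $V$ is even, $a_{i+k}=a_i$. Since $V$ is not homogeneous, it has a vertex different from the origin.

\begin{lem}\label{not radial}
The numbers $a_i$ are not all zero.
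\end{lem}

\begin{proof}
Let $X_0\neq0$ be a vertex farthest from the origin. The bounded edges leaving $X_0$ point into the open half-plane $\{e: e\cdot X_0<0\}$. If all $a_i$ vanish, an unbounded edge at $X_0$ has direction $\pm X_0/|X_0|$. So all edges at $X_0$ point into this half-plane, except for one edge of multiplicity one. This contradicts Lemma \ref{parity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cone}(ii)]
It is enough to consider $k$-tuples without a vertical line. We parametrize them by the slopes $\tau_i=\tan\theta_i$, where $-\pi/2<\theta_1<\dots<\theta_k<\pi/2$. Write
\[
V=\max_{1\leq\alpha\leq N}(q_\alpha\cdot X+d_\alpha),
\]
with one affine function for each face, and with $q_i=p_i$ for $i\leq2k$. The \emph{type} of $V$ consists of $N$ and the list of pairs of adjacent faces, together with the multiplicities $|q_\alpha-q_\beta|$. There are countably many types.

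Fix a type. The condition that $(q_\alpha,d_\alpha)$ define an even net of this type satisfying \eqref{exc} is a first order statement about $(\tau,q,d)$ with rational coefficients. By the Tarski-Seidenberg theorem, the set $S$ of those $\tau$ for which such a net exists is semialgebraic over $\mathbb Q$. We claim that $S$ has empty interior. It is then contained in the zero set of a nonzero polynomial with rational coefficients, and (ii) follows.

Suppose that $S$ has an interior point. A semialgebraic map has a semialgebraic section over its image, and a semialgebraic function is $C^1$ on a dense open set \cite{BCR}. So on an open set of angles $\theta$ we have nets of the given type whose slopes $q_\alpha$ are $C^1$ functions of $\theta$. Fix a point of this set, and denote by a dot the derivative in an arbitrary direction $\dot\theta\in\R^k$. We put $\dot\theta_{i+k}=\dot\theta_i$.

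For adjacent faces, $|q_\alpha-q_\beta|$ is constant, and so
\[
(q_\alpha-q_\beta)\cdot(\dot q_\alpha-\dot q_\beta)=0 .
\]
The vector $q_\alpha-q_\beta$ is normal to the common edge. Hence the piecewise constant vector field which equals $\dot q_\alpha$ on the face $\alpha$ is divergence free.

Let $X_i$ be the point where the $i$-th unbounded edge meets a large circle centered at the origin. Denote by $\perp$ the counterclockwise rotation by $\pi/2$. The flux of our vector field through the circle vanishes, and $\dot p_i-\dot p_{i-1}=\dot\nu_i=-\dot\theta_ie_i$. Therefore
\[
0=\sum_{i=1}^{2k}\dot p_i\cdot(X_{i+1}-X_i)^\perp=\sum_{i=1}^{2k}\dot\theta_i\,e_i\cdot X_i^\perp=-2\sum_{i=1}^ka_i\dot\theta_i .
\]
Since $\dot\theta$ is arbitrary, all $a_i$ vanish. This contradicts Lemma \ref{not radial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cone}(iii)]
Let $k\leq3$, and let $H$ be the convex hull of the vertices of $V$. It is symmetric about the origin and is not a point. At an extreme point of $H$ the bounded edges point into an open half-plane. By Lemma \ref{parity}, at least two unbounded edges start there. There are at most six unbounded edges, so $H$ is a segment $[-X_0,X_0]$, and at most three of them start at $X_0$.

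The polygon $\partial V(X_0)$ therefore has two or three sides of length $1$ coming from unbounded edges, and at most one further side. Its perimeter is even. By the strict triangle inequality, the only possibility is a rhombus. So two of the unbounded edges at $X_0$ have opposite directions $\pm e$. By symmetry the same is true at $-X_0$. Then $V$ has two unbounded edges with direction $e$, a contradiction.
\end{proof}

For $k=4$, take four distinct unit vectors in the open right half-plane with sum $(2,0)$. Draw the rays with these directions from $(1,0)$ and the opposite rays from $(-1,0)$, and join the two points by an edge of multiplicity two. These are the edges of a net satisfying \eqref{exc}. Adding lines through the origin, we see that $\mathcal E_k\neq\emptyset$ for all $k\geq4$.

\section{Deformation to the sine-Gordon equation}

We treat the two existence statements together. Let $\mathcal S$ be the set of pairs $(t,u)$, where $t\in[0,1]$ and $u$ is a $2k$-end solution for $W_t$ which satisfies the following condition.
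\begin{itemize}
\item[(A)] For Theorem \ref{thm ends}: the first $k$ ends of $u$ are $\ell_1,\dots,\ell_k$.
\item[(B)] For Theorem \ref{thm cone}: $u$ is symmetric and its angles $\theta_i$ are those of a fixed $k$-tuple of lines in the neighborhood given by Proposition \ref{bound B}.
\end{itemize}
By Propositions \ref{compact}, \ref{bound A} and \ref{bound B}, the set $\mathcal S$ is compact. Propositions \ref{compact} and \ref{bound A} also give the compactness asserted in Theorem \ref{thm ends}. Arguing by contradiction with Proposition \ref{compact}, we see that \eqref{exp} holds on $\mathcal S$ with uniform constants. Likewise there is $\vartheta>0$ such that, on $\mathcal S$,
\begin{equation}\label{angles}
\vartheta<\theta_{i+1}-\theta_i<\pi-\vartheta\quad\mbox{for all }i.
\end{equation}
We must show that $\mathcal S$ contains a pair with $t=1$.

\subsection{The integrable case}
For $t=0$, the function $v=\pi u$ solves $-\Delta v=\sin v$. Given $\theta_1<\dots<\theta_k<\theta_1+\pi$ and $b\in\R^k$, define for $\epsilon\in\{\pm1\}^k$
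\[
w_\epsilon=\exp\Big(\frac12\sum_{i}\epsilon_i(\nu_i\cdot X+b_i)+\frac14\sum_{i<l}A_{il}\epsilon_i\epsilon_l\Big),\qquad A_{il}=\log\frac{|\nu_i-\nu_l|^2}{|\nu_i+\nu_l|^2}.
\]
Call $\epsilon$ even or odd according to the number of its positive entries, and put
\[
u_{\theta,b}=1-\frac4\pi\arctan\frac{\sum_{\epsilon\ \rm odd}w_\epsilon}{\sum_{\epsilon\ \rm even}w_\epsilon}.
\]
Up to sign, these are the Hirota solutions of \cite{LW}, after cancelling a common factor in the quotient and shifting the phases $b_i$. Replacing one pair $(\nu_i,b_i)$ by its negative only changes the sign of $u_{\theta,b}$. So the main results of \cite{LW} can be stated as follows.

\begin{thm}[Liu and Wei]\label{thm LW}
The $2k$-end solutions for the potential $W_0$ are exactly the functions $u_{\theta,b}$. Every bounded solution of $-\Delta\psi+W_0''(u_{\theta,b})\psi=0$ is a linear combination of the functions $\partial_{b_i}u_{\theta,b}$.
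\end{thm}

Along the $i$-th end, $i\leq k$, the two dominant terms $w_\epsilon$ have $\epsilon_l=\operatorname{sgn}(i-l)$ for $l\neq i$. Along the opposite end these signs are reversed. Hence the ends of $u_{\theta,b}$ are given by
\begin{equation}\label{SG ends}
\theta_{i+k}=\theta_i+\pi,\quad a_i=-b_i-\kappa_i,\quad a_{i+k}=b_i-\kappa_i,\qquad\kappa_i=\frac12\sum_{l\neq i}A_{il}\operatorname{sgn}(i-l).
\end{equation}
Replacing $\epsilon$ by $-\epsilon$, we also find
\begin{equation}\label{SG sym}
u_{\theta,-b}(-X)=(-1)^ku_{\theta,b}(X).
\end{equation}
So in both cases $\mathcal S$ contains exactly one pair $(0,u^0)$ with $t=0$. In case (A), $b$ is determined by $a_1,\dots,a_k$. In case (B), $b=0$. Let $\theta_i^0$ be the angles of $u^0$.

\subsection{The Fredholm map}
The setting follows that of del Pino, Kowalczyk and Pacard \cite{DKP}. In case (A), let $\mathcal D$ be the set of configurations which satisfy \eqref{angles} and have the given first $k$ ends. In case (B), let $\mathcal D$ be the set of configurations with the given angles and with $a_{i+k}=a_i$. In both cases $\mathcal D$ is an open convex subset of a finite dimensional affine space. We denote its points by $z$.

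Choose a smooth partition of unity $\chi_1,\dots,\chi_{2k}$ on $\R^2$, depending smoothly on $z$, as follows. For $|X|\geq1$, $\chi_i$ depends only on the polar angle. It equals the characteristic function of $\Omega_i$, except within an angle $\vartheta/10$ of $\partial\Omega_i$. In case (B) we also require $\chi_{i+k}(-X)=\chi_i(X)$. Put
\[
\bar u_{t,z}=\sum_i\chi_ig_i .
\]

To follow the moving directions we use the maps given in polar coordinates by
\[
\Phi_z(r,\omega)=\Big(r,\ \omega+\rho(r)\sum_i(\theta_i-\theta_i^0)\,\eta_i(\omega)\Big).
\]
Here $0\leq\rho\leq1$ is smooth, vanishes near $0$ and equals $1$ for $r\geq1$. The functions $\eta_i$ form a smooth partition of unity on the circle, with $\eta_i=1$ near $\theta_i^0$. On $[\theta_i^0,\theta_{i+1}^0]$ only $\eta_i$ and $\eta_{i+1}$ are nonzero, and
\[
0\leq\eta_{i+1}'\leq\big(\theta_{i+1}^0-\theta_i^0-\vartheta/2\big)^{-1}.
\]
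By \eqref{angles}, $\Phi_z$ is a diffeomorphism. It preserves $|X|$. Outside $B_1$ it is homogeneous, and it is a rotation in a fixed cone around each direction $\theta_i^0$. In case (B) it is the identity.

Let $\langle X\rangle=(1+|X|^2)^{1/2}$, and let $H^2_\gamma$ and $L^2_\gamma$ be the spaces of functions $\varphi$ such that $e^{\gamma\langle X\rangle}\varphi$ belongs to $H^2(\R^2)$ and $L^2(\R^2)$ respectively. We fix $\gamma>0$ small compared with the spectral gap $\mu$ and with the exponential rates in \eqref{exp} and in the decay of $\bar u_{t,z}$ away from the ends. Extend $W_0$ and $W$ smoothly to $\R$ with positive second derivatives outside $(-1,1)$. Define
\[
F(t,z,\varphi)=\big(-\Delta u+W_t'(u)\big)\circ\Phi_z,\qquad u=\bar u_{t,z}+\varphi\circ\Phi_z^{-1}.
\]
In case (B), we restrict both the domain and the target of $F$ to functions with the parity $\varphi(-X)=(-1)^k\varphi(X)$.

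The map $F:[0,1]\times\mathcal D\times H^2_\gamma\to L^2_\gamma$ is smooth. Indeed, the pulled back Laplacian has bounded coefficients depending smoothly on $z$. The function $\bar u_{t,z}\circ\Phi_z$ depends smoothly on $(t,z)$ in $L^\infty$, because for $|X|\geq 1$ it is independent of the angles in the cones where $\Phi_z$ is a rotation, and exponentially close to $\pm1$ elsewhere. The error $F(t,z,0)$ and its derivatives decay exponentially. Finally, $H^2(\R^2)\subset L^\infty$.

If $F(t,z,\varphi)=0$, then $|u|\leq1$ by the maximum principle, and so $(t,u)\in\mathcal S$. Conversely, by \eqref{exp}, every element of $\mathcal S$ gives a zero of $F$, and $F^{-1}(0)$ is compact.

Write $g_i'=\partial g_i/\partial y_i$, and put $Z_i=\chi_ig_i'$ and $Y_i=\chi_ix_ig_i'$.

\begin{lem}\label{linear}
Let $u=\bar u_{t,z}+\varphi\circ\Phi_z^{-1}$ and $\mathcal L=-\Delta+W_t''(u)$.
\begin{itemize}
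\item[(i)] The operator $\mathcal L:H^2_\gamma\to L^2_\gamma$ is Fredholm.
\item[(ii)] Suppose that $(t,u)\in\mathcal S$, $\psi\in L^2_{-\gamma}$ and $\mathcal L\psi=0$. Then there are numbers $\alpha_i,\beta_i$ such that
\[
\psi-\sum_i(\alpha_iZ_i+\beta_iY_i)\in H^2_\gamma .
\]
\end{itemize}
\end{lem}

\begin{proof}
\textbf{Step 1.} Consider $\mathcal L_i=-\Delta+W''(g_i)$ on the whole plane, in the coordinates $(x,y)=(x_i,y_i)$. Let
\[
\Pi f=f_0(x)g_i'(y),\qquad f_0(x)=\frac1\sigma\int_\R fg_i'\,dy .
\]
The projection $\Pi$ commutes with $\mathcal L_i$. By the spectral gap, $\mathcal L_i+\Pi$ is an isomorphism from $H^2$ to $L^2$. Conjugation with $e^{\pm\gamma\langle X\rangle}$ changes this operator by $O(\gamma)$ in norm. So it is also an isomorphism from $H^2_{\pm\gamma}$ to $L^2_{\pm\gamma}$. For $f\in L^2_\gamma$, set
\[
G_if=(\mathcal L_i+\Pi)^{-1}(f-\Pi f)-g_i'(y)\int_x^\infty(s-x)f_0(s)\,ds .
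\]
Then $\mathcal L_iG_if=f$ and $G_if\in L^2_{-\gamma}$. Also $G_i\mathcal L_i\varphi=\varphi$ for $\varphi\in H^2_\gamma$. On every half-plane $\{x\geq-C\}$, the $H^2_\gamma$ norm of $G_if$ is controlled by the $L^2_\gamma$ norm of $f$.

If $\psi\in L^2_{-\gamma}$ solves $\mathcal L_i\psi=0$, then $\psi-\Pi\psi$ lies in the kernel of $\mathcal L_i+\Pi$ and so vanishes. Hence $\psi=(\alpha+\beta x)g_i'$ for some constants $\alpha$ and $\beta$.

\textbf{Step 2.} Let $\tilde\chi_i$ be a cutoff function which equals $1$ on the support of $\chi_i$. We choose it homogeneous of degree zero for large $|X|$, and supported there in a slightly wider cone. By \eqref{angles}, its support lies in a half-plane $\{x_i\geq-C\}$. On this support, $W''(u)-W''(g_i)$ tends to zero at infinity. The derivatives of $\chi_i$ and $\tilde\chi_i$ also tend to zero.

Put $Gf=\sum_i\tilde\chi_iG_i(\chi_if)$. The operators
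\[
\mathcal L\tilde\chi_i-\tilde\chi_i\mathcal L_i\qquad\mbox{and}\qquad\chi_i\mathcal L-\mathcal L_i\chi_i
\]
are of first order, with coefficients tending to zero at infinity. So they are compact from $H^2_\gamma$ to $L^2_\gamma$. It follows that $\mathcal LG$ and $G\mathcal L$ differ from the identity by compact operators. This proves (i).

\textbf{Step 3.} In (ii), elliptic estimates give $|\psi|+|\nabla\psi|\leq Ce^{\gamma|X|}$. At points of the support of $\nabla\chi_i$ far from the origin, we have $W''(u)\geq c$ on a ball of radius $c|X|$. By the maximum principle,
\[
|\psi|+|\nabla\psi|\leq Ce^{(2\gamma-c)|X|}
\]
at these points. Together with \eqref{exp}, this shows that $f_i:=\mathcal L_i(\chi_i\psi)$ belongs to $L^2_\gamma$. By Step 1, $\chi_i\psi-G_if_i=(\alpha_i+\beta_ix_i)g_i'$. Multiplying by $\tilde\chi_i$ and summing over $i$, we obtain (ii).
\end{proof}

\begin{lem}\label{iso}
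At the zero corresponding to $(0,u^0)$, the derivative of $F(0,\cdot,\cdot)$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\mathcal L$ be the linearized operator at $u^0$, and let $\mathcal J$ be the space of all solutions of $\mathcal L\psi=0$ in $L^2_{-\gamma}$. We call $(\alpha_i,\beta_i)$ the \emph{data} of $\psi\in\mathcal J$. By Green's formula,
\begin{equation}\label{Green}
\int\psi\,\mathcal LZ_i=\sigma\beta_i,\qquad\int\psi\,\mathcal LY_i=-\sigma\alpha_i,\qquad\sum_i(\alpha_i\tilde\beta_i-\beta_i\tilde\alpha_i)=0
\end{equation}
for $\psi,\tilde\psi\in\mathcal J$. The last identity shows that the data of $\mathcal J$ form a subspace of $\R^{4k}$ of dimension at most $2k$.

The derivatives of $u_{\theta,b}$ with respect to $(\theta,b)$ belong to $\mathcal J$, and their data are $(\alpha_i,\beta_i)=-(\dot a_i,\dot\theta_i)$. By \eqref{SG ends} these data already fill a space of dimension $2k$. An element of $\mathcal J$ with zero data is bounded, and so it vanishes by Theorem \ref{thm LW} and \eqref{SG ends}. Hence $\mathcal J$ is spanned by the derivatives of $u_{\theta,b}$. This has two consequences.
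\begin{itemize}
\item[(a)] If the data of $\psi\in\mathcal J$ vanish on the first $k$ ends, or on the last $k$ ends, then $\psi=0$. This follows from \eqref{SG ends}.
\item[(b)] In case (B), if $\psi\in\mathcal J$ satisfies $\psi(-X)=(-1)^k\psi(X)$ and all $\beta_i$ vanish, then $\psi=0$. Indeed, $\psi$ is a combination of the functions $\partial_{b_i}u_{\theta,b}$ at $b=0$, and by \eqref{SG sym} these have the opposite parity.
\end{itemize}

At the zero under consideration $\Phi_z$ is the identity. The derivative of $F(0,\cdot,\cdot)$ sends $(\dot z,\dot\varphi)$ to $\mathcal L\dot u$, where $\dot u$ is the corresponding variation of $u$. We have
\[
\dot u=-\sum_i(\dot a_iZ_i+\dot\theta_iY_i)+\dot\varphi+\mathcal R\dot z,
\]
with $\mathcal R$ a linear map into $H^2_\gamma$. Here we use that $u^0-\bar u$ and its derivatives decay at a rate larger than $\gamma$. If $\mathcal L\dot u=0$, then $\dot u=0$, by (a) in case (A) and by (b) in case (B). Then $\dot z=0$ and $\dot\varphi=0$.

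The range is closed by Lemma \ref{linear}(i). Suppose that $\psi\in L^2_{-\gamma}$ annihilates it, where in case (B) we take $\psi$ with the parity of $u^0$. Then $\psi\in\mathcal J$. In case (A), $\psi$ also annihilates $\mathcal LZ_i$ and $\mathcal LY_i$ for $i>k$, so $\psi=0$ by \eqref{Green} and (a). In case (B), $\psi$ annihilates $\mathcal L(Z_i+Z_{i+k})$, and by parity the two terms contribute equally. So all $\beta_i$ vanish, and $\psi=0$ by (b).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm ends} and Theorem \ref{thm cone}(i)]
The derivative of $F$ with respect to $\varphi$ is conjugate to $\mathcal L$. In case (B), $\mathcal L$ commutes with the reflection $X\mapsto-X$, so its restriction to functions of a given parity is Fredholm too. Thus $F$ is a Fredholm map by Lemma \ref{linear}(i). Its domain is connected, so by Lemma \ref{iso} it has index $1$.

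Suppose that $F$ has no zero with $t=1$. Fredholm maps are locally proper \cite{Smale}. So the compact set $F^{-1}(0)$ has a relatively open neighborhood $\mathcal O$, with closure contained in $\{t<1\}$, such that $F$ is proper on this closure. There is exactly one zero with $t=0$. By Lemma \ref{iso}, we can choose $\mathcal O$ so that $F$ maps $\mathcal O\cap\{t=0\}$ diffeomorphically onto a neighborhood of $0$.

By the Sard-Smale theorem \cite{Smale}, $F$ has a regular value $f$ so close to $0$ that it belongs to this neighborhood and not to the closed set $F(\partial\mathcal O)$. Then $F^{-1}(f)\cap\mathcal O$ is a compact one dimensional manifold with exactly one boundary point, which is impossible. Hence $\mathcal S$ contains a pair with $t=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{six}]
Let $e_1,e_2,e_3$ be distinct unit vectors in an open half-plane, with $e_2$ in the middle. Then $(e_1+e_3)\cdot e_2>0$, and so $|e_1+e_2+e_3|>1$. Thus Theorem \ref{thm ends} applies.

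Conversely, for a six-end solution at least one of the triples $(e_1,e_2,e_3)$ and $(e_4,e_5,e_6)$ spans an angle less than $\pi$. The two triples have opposite sums, so both sums are longer than $1$. By \eqref{half}, each triple lies in an open half-plane. The same argument applies to any three consecutive ends.

The last assertion follows from parts (i) and (iii) of Theorem \ref{thm cone}.
\end{proof}

\end{document}
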